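\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\HU}{\widetilde{\Upsilon}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\writhe}{\operatorname{wr}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\Ang}{\operatorname{Ang}}
\newcommand{\Hm}{\mathcal{H}_\mu}

\begin{document}
\title[Upsilon extends to measure-preserving homeomorphisms]{The homogenization of Upsilon extends from braids to measure-preserving homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the homogenized Upsilon invariant of braids has a limit when the number of strands tends to infinity and the parameter of Upsilon tends to zero at the reciprocal rate. The limit is an invariant of an arbitrary compactly supported homeomorphism of the plane together with a non-atomic invariant measure, and it is continuous in both. For each measure it is a homogeneous quasimorphism, and for area it is Lipschitz in Hofer's metric. It follows that the average linking number extends to a homomorphism on all homeomorphisms preserving a given non-atomic measure. For area, this derives the solution of the simplicity conjecture from knot concordance. We also show that the singularities of Upsilon for closures of $5$-braids form an infinite set, which answers a question of Feller and Hubbard in the negative.
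\end{abstract}
\maketitle

\section{Introduction}

Let $B_n$ be the braid group with standard generators $\sigma_1,\dots,\sigma_{n-1}$, and write $\writhe(\beta)$ for the exponent sum of a braid $\beta$. The Upsilon invariant of Ozsv\'ath, Stipsicz, and Szab\'o~\cite{OSS} is a piecewise linear function $\Upsilon_K\colon[0,1]\to\R$ that depends only on the concordance class of the knot $K$. Its \emph{homogenization} is the braid invariant
\[\HU_\beta(t)=\lim_{k\to\infty}\tfrac1k\,\Upsilon_{\widehat{\beta^k\varepsilon_k}}(t),\]
where the $\varepsilon_k$ are any braids of bounded word length for which the closures are knots~\cite{Bra,FH}. We think of each strand as carrying a \emph{mass} $\kappa\in(0,\frac12]$ and use the normalization
\begin{equation}\label{eq:phi}
\phi_\kappa(\beta)=\tfrac12\HU_\beta(2\kappa)+\tfrac\kappa2\writhe(\beta).
\end{equation}
Feller and Hubbard~\cite{FH} discovered that the first interesting piece of this function is dynamical. It vanishes while $n\kappa\le1$, and for $\frac1n\le\kappa\le\frac1{n-1}$ it equals $(n\kappa-1)\,\omega(\beta)$, where $\omega$ is the fractional Dehn twist coefficient. This is the source of their theorem on the braid index. For larger $\kappa$ they gave no interpretation, and they asked how regular the function is.

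We show that the entire function is dynamical: it is the discrete form of an invariant of measure-preserving homeomorphisms.

A \emph{system} is a pair $(f,\mu)$, where $f$ is a compactly supported homeomorphism of $\R^2$ and $\mu\neq0$ is a finite $f$-invariant Borel measure with compact support. We write $|\mu|$ for the total mass. A sequence of systems \emph{converges} if all supports lie in one bounded set, the homeomorphisms converge uniformly, and the measures converge weakly. A system is \emph{braided} if $\mu$ gives the same mass $\kappa\le\frac12$ to each point of a finite set $P$ and no mass elsewhere. In that case the isotopy class of $f$ relative to $P$ is a braid $\beta$, defined up to conjugacy, and we set $\phi(f,\mu)=\phi_\kappa(\beta)$.

\begin{theorem}\label{thm:main}
Every system $(f,\mu)$ with $\mu$ non-atomic is a limit of braided systems. There is a number $\Phi(f,\mu)$ such that
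\[\lim_{k\to\infty}\phi(f_k,\mu_k)=\Phi(f,\mu)\]
for every sequence of braided systems $(f_k,\mu_k)$ converging to $(f,\mu)$. The function $\Phi$ is continuous on the space of non-atomic systems, and it is invariant under conjugation by compactly supported homeomorphisms.
\end{theorem}

No smoothness is assumed, and neighboring strands of the approximating braids may wind around each other arbitrarily. So neither summand in~\eqref{eq:phi} is under control; only their sum is. The theorem applies, for instance, to any sequence of periodic orbits of $f$ that equidistributes to $\mu$. If $\mu$ is ergodic, it also applies to long segments of almost any orbit, closed up at recurrence times.

Let $\Hm$ be the group of all $f$ for which $(f,\mu)$ is a system. If $f$ is a $C^1$ diffeomorphism, let $\Ang_f(z,w)$ be the number of turns made by the vector $f_\tau(z)-f_\tau(w)$ during a compactly supported isotopy $f_\tau$ from the identity to $f$. The \emph{average linking number} is $\Lk(f,\mu)=\iint\Ang_f\,d\mu\,d\mu$. For area it is a multiple of the Calabi invariant~\cite{GG97}.

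\begin{theorem}\label{thm:props}
Let $\mu$ be non-atomic and let $f\in\Hm$.
\begin{enumerate}[I)]
\item $\Phi(\cdot,\mu)$ is a homogeneous quasimorphism on $\Hm$ of defect at most $|\mu|$. It vanishes on elements supported in a closed disk of mass less than $1$.
\item Suppose $\mu$ is carried by the interiors of $n$ disjoint closed disks, each of mass $\kappa<\frac12$, and $f$ permutes the disks with braid $\beta$. Then $\Phi(f,\mu)=\phi_\kappa(\beta)$.
\item If $f$ is a $C^1$ diffeomorphism, then $\Phi(f,s\mu)=\frac{s^2}2\Lk(f,\mu)+O(s^{9/5})$ as $s\to\infty$.
\item Let $\mu$ be area on a round open disk $D$, scaled to have total mass $s$, and let $k$ be the number of positive integers less than $s$. Let $\psi_H$ be the time-one map of a smooth Hamiltonian $H_\tau$ with compact support in $D$. If $f$ has compact support in $D$, then
\[k\int_0^1\min H_\tau\,d\tau\le\Phi(f\psi_H,\mu)-\Phi(f,\mu)\le k\int_0^1\max H_\tau\,d\tau.\]
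If $H=H(a)$ depends only on the area $a$ enclosed by the concentric circle through a point, then $\Phi(\psi_H,\mu)=H(1)+\dots+H(k)$.
\end{enumerate}
\end{theorem}

Our sign convention in IV is that $H(a)$ rotates the circle of area $a$ counterclockwise by $-H'(a)$ turns. Part II says that $\Phi$ determines $\HU$ completely. Parts I and III have the following consequence.

\begin{corollary}\label{cor:ext}
For every non-atomic $\mu$, the average linking number of $C^1$ diffeomorphisms extends to a homomorphism $\Hm\to\R$. In particular, $\Hm$ is not perfect, and neither is any subgroup that contains a diffeomorphism with $\Lk\neq0$.
\end{corollary}

For area, this is known. Whether the group of compactly supported area-preserving homeomorphisms of the disk is simple was asked by Fathi~\cite{Fat}. Cristofaro-Gardiner, Humili\`ere, and Seyfaddini~\cite{CHS} showed that it is not perfect, and together with Mak and Smith they extended the Calabi invariant to it~\cite{CHMSS,CHMSS2}. Quasimorphisms with the properties in I and IV go back to Entov and Polterovich~\cite{EP} and to the link spectral invariants of~\cite{CHMSS,PS}. All of these works use Floer theory of the Hamiltonian diffeomorphism, or of Lagrangians moved by it. Here the only Floer-theoretic input is a short list of known properties of a knot invariant. Since no symplectic form is involved, the measure is allowed to vary and to be singular. To our knowledge Corollary~\ref{cor:ext} is new for singular measures, such as those carried by Cantor sets. We do not prove that $\Phi$ agrees with the symplectic invariants; see Question~\ref{q:spectral}.

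Passing from knot invariants to dynamics is an idea of Gambaudo and Ghys. They averaged signatures of braids with a fixed number of strands to get quasimorphisms on groups of diffeomorphisms~\cite{GG04}, and Brandenbursky did the same for other concordance invariants~\cite{Bra}. When the number of strands grows, the signature and the invariants treated by Baader yield only multiples of the asymptotic linking number~\cite{GG01,Baa}. We get a function of $s$ instead because $\Upsilon$ has a parameter, which we send to zero as the number of strands grows.

Finally, we return to the regularity of $\Upsilon$. Feller and Hubbard asked whether the singularities of $\Upsilon_K$, for $K$ the closure of an $n$-braid, are always of the form $2p/q$ with $q\le n$~\cite[Question~7.2]{FH}. The inequalities behind Theorem~\ref{thm:main} allow an exact calculation that answers this question.

\begin{theorem}\label{thm:sing}
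For $M\ge1$, consider the $5$-braid
\[\beta_M=\xi^M(\sigma_1\sigma_2)\xi^M(\sigma_1\sigma_2)^{-1},\qquad\text{where }\xi=(\sigma_3\sigma_4)^3\sigma_1^{-2}.\]
For $\frac23\le t\le\frac45$, we have
\[\HU_{\beta_M}(t)=2M(t-2)+\min\{M(4-5t),\,2-2t\}.\]
Consequently, the singularities of $\Upsilon_K$, as $K$ ranges over knots that are closures of $5$-braids, include infinitely many points of $(\frac23,\frac45)$. None of these is of the form $2p/q$ with $q\le5$.
\end{theorem}

\subsection*{Organization}
Section~\ref{sec:background} collects the properties of $\Upsilon$ that we use and translates them to $\phi_\kappa$. In Section~\ref{sec:estimates}, we prove estimates that depend on the total mass but not on the number of strands. The central one, Proposition~\ref{prop:small}, says that a homeomorphism close to the identity hardly changes $\phi_\kappa$. Theorem~\ref{thm:main} is proved in Section~\ref{sec:limit}, and Theorem~\ref{thm:props} and Corollary~\ref{cor:ext} in Section~\ref{sec:props}. Section~\ref{sec:examples} treats the examples of Theorem~\ref{thm:sing}, and Section~\ref{sec:questions} lists open questions.

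\section{Background on the homogenization of Upsilon}\label{sec:background}

Set $Q(m)=\sum_{j\ge1}\max\{m-j,0\}$. This function vanishes on $[0,1]$, has slope $\lfloor m\rfloor$ at $m$, and satisfies $\frac12m(m-1)\le Q(m)\le\frac12m^2$.

\begin{prop}\label{prop:U}
For $t=2\kappa\in[0,1]$, the following hold.
\begin{enumerate}[(U1)]
\item \cite{OSS} $\Upsilon$ is a concordance homomorphism, and $|\Upsilon_K(t)|\le t\,g_4(K)$.
\item \cite{OSS,FK} For torus knots, $\Upsilon_{T_{r,rk+1}}(t)=k\bigl(2Q(r\kappa)-\kappa r(r-1)\bigr)$ when $k\ge0$.
\item \cite[Theorem~1.1]{Zem} If $K'$ arises from $K$ by a positive full twist on $r$ coherently oriented strands, then $\Upsilon_{K'}(t)\ge\Upsilon_K(t)+\Upsilon_{T_{r,r+1}}(t)$.
\item \cite{Chen} If $p>0$ and $t\le2/p$, then the $(p,q)$-cable $K_{p,q}$ satisfies
\[\left|\Upsilon_{K_{p,q}}(t)-\Upsilon_K(pt)+\tfrac t2(p-1)q\right|\le\tfrac t2(p-1).\]
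\end{enumerate}
\end{prop}

Property (U3) is Zemke's inequality for the annulus in $(S^3\times[0,1])\#\overline{\mathbb{CP}}{}^2$ that realizes the twist.

We identify $B_n$ with the compactly supported mapping class group of the plane with $n$ marked points, so that $\sigma_i$ is a counterclockwise half twist. Each marked point has mass $\kappa$. Throughout, $m=n\kappa$ is the total mass, $\Delta^2$ is the full twist, and $\phi=\phi_\kappa$. The positive Dehn twist along the boundary of a disk $U$ is denoted $T_U$.

\begin{lemma}\label{lem:basic}
Let $\beta\in B_n$.
\begin{enumerate}[a)]
\item $\phi$ is a homogeneous quasimorphism. In particular, it is invariant under conjugation and additive on commuting braids. It is additive under disjoint union, and $\phi_\kappa(\beta)$ is continuous in $\kappa$.
\item $\phi(\beta\sigma_i)\ge\phi(\beta)$.
\item $\phi(\Delta^2)=Q(m)$. If $m\le1$, then $\phi$ vanishes identically.
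\item If $\gamma$ is supported in a disk of mass $a$, then $|\phi(\beta\gamma)-\phi(\beta)-\phi(\gamma)|\le a$. In particular, $\phi$ has defect at most $m$.
\item If the disk $U$ has mass $a$, then $\phi(\beta T_U)\ge\phi(\beta)+Q(a)$.
\item Let $\beta'$ arise from $\beta$ by replacing each strand with $p$ strands, braided arbitrarily inside a thin tube. If $p\kappa\le\frac12$, then $\phi_\kappa(\beta')=\phi_{p\kappa}(\beta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (a) and (b) and the vanishing in (c) are contained in~\cite[Lemmas~3.2 and~3.4, Proposition~3.5]{FH}. The value $\phi(\Delta^2)$ follows from (U2).

For (d), we argue as in~\cite[Appendix~A]{FH}. After conjugating, $\gamma$ lies on the first $r=a/\kappa$ strands. In a closed braid that contains $\gamma$, join each of these $r$ strands just below $\gamma$ to the corresponding strand just above $\gamma$ by a band. These band moves delete $\gamma$ and split off a copy of $\widehat\gamma$. Thus $rk$ band moves turn the closure of $(\beta\gamma)^k$ into the split union of $\widehat{\beta^k}$ and $k$ copies of $\widehat\gamma$. At most $rk$ more merge those copies into $\widehat{\gamma^k}$. Boundedly many further bands produce knots and a connected sum. The resulting cobordism has genus at most $rk+O(1)$, so (U1) gives $|\HU_{\beta\gamma}(t)-\HU_\beta(t)-\HU_\gamma(t)|\le tr$. This is (d).

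For (e), apply (U3) $k$ times to pass from the closure of $\beta^k\varepsilon_k$ to that of $(\beta T_U)^k\varepsilon_k$, and use (U2).

For (f), first let $\beta'$ be the blackboard cable $\beta^{(p)}$, whose writhe is $p^2\writhe(\beta)$. The closure of $(\beta^k\varepsilon_k)^{(p)}\sigma_1\cdots\sigma_{p-1}$ is the $(p,\,p\writhe(\beta^k\varepsilon_k)+1)$-cable of the closure of $\beta^k\varepsilon_k$. By (U4),
\[\HU_{\beta^{(p)}}(t)=\HU_\beta(pt)-\tfrac t2\,p(p-1)\writhe(\beta),\]
which is the claim. In general, choose $k>0$ with $\beta^k$ pure. Then $(\beta')^k$ is the product of $(\beta^k)^{(p)}$ and a braid that commutes with it and is supported in $n$ disjoint disks of mass $p\kappa$. The latter braid has $\phi=0$ by (a) and (c).
\end{proof}

Write $\alpha\le\beta$ if $\alpha^{-1}\beta$ is a product of conjugates of the generators $\sigma_i$. This partial order is invariant under left and right multiplication, and $\phi$ is monotone for it by (a) and (b). Also define
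\[\|\gamma\|=\sup_{\beta\in B_n}|\phi(\beta\gamma)-\phi(\beta)|.\]
This is subadditive and invariant under conjugation and inversion. By (c) and (d), a braid supported in a disk of mass $a\le1$ has $\|\gamma\|\le a$.

Let $\delta=\sigma_1\cdots\sigma_{n-1}$ and $\bar\delta=\sigma_{n-1}\cdots\sigma_1$. The braid $\pi=\delta\bar\delta$ equals $\Delta^2T^{-1}$, where $T$ is the full twist on the last $n-1$ strands. Since $\Delta^2$ is central, (e) gives
\begin{equation}\label{eq:push}
\phi(\beta\pi)\le\phi(\beta)+Q(m)-Q(m-\kappa)\le\phi(\beta)+m\kappa.
\end{equation}
Because $1\le\delta\le\pi$, we conclude that
\begin{equation}\label{eq:shift}
\|\delta\|\le m\kappa.
\end{equation}
So shifting all $n$ strands by one position costs about as much as a single crossing. Inequality~\eqref{eq:push} also yields a symmetry, which we need only in Section~\ref{sec:examples}.

\begin{lemma}\label{lem:sphere}
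If $m$ is an integer, then $\psi=\phi-\frac{(m-1)\kappa}{2(n-1)}\writhe$ descends to the mapping class group of the sphere with $n$ marked points.
\end{lemma}
\begin{proof}
That group is the quotient of $B_n$ by the normal closure of $\pi$ and $\Delta^2$; see~\cite{FM}. Since $Q(m)=\frac12m(m-1)$, we have $\psi(\beta\Delta^2)=\psi(\beta)$. Since $Q(m)-Q(m-\kappa)=(m-1)\kappa$, inequality~\eqref{eq:push} gives $\psi(\beta\pi')\le\psi(\beta)$ for all $\beta$ and all conjugates $\pi'$ of $\pi$. But
\[\Delta^4=\delta^n\bar\delta^n=(\delta^{n-1}\pi\delta^{1-n})\cdots(\delta\pi\delta^{-1})\,\pi\]
is a product of such conjugates. Hence all these inequalities are equalities.
\end{proof}

\section{Estimates that are uniform in the number of strands}\label{sec:estimates}

The next lemma uses a commutator trick from Hofer geometry, due to Sikorav~\cite{Sik} and to Burago, Ivanov, and Polterovich~\cite{BIP}.

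\begin{lemma}\label{lem:blocks}
Suppose that $\gamma\in B_n$ is a disjoint union of braids on consecutive blocks of $R$ strands, where the first and the last block may be shorter. If $R\kappa\le1$, then $\|\gamma\|\le(3+2m)R\kappa$.
\end{lemma}
\begin{proof}
The two end blocks contribute at most $2R\kappa$, so we may discard them. Conjugation by $S=\delta^R$ takes each remaining block to the next one. Hence $\gamma=\prod_{j=0}^{l-1}S^j\alpha_jS^{-j}$, where all $\alpha_j$ are supported in one block. Put
\[\gamma_j=\alpha_j\alpha_{j+1}\cdots\alpha_{l-1}\qquad\text{and}\qquad\Gamma=\prod_{j=1}^{l-1}S^j\gamma_jS^{-j}.\]
Comparing block by block shows that $\gamma=\gamma_0\cdot\Gamma S^{-1}\Gamma^{-1}S$. By~\eqref{eq:shift}, we get $\|\gamma\|\le\|\gamma_0\|+2\|S\|\le R\kappa+2Rm\kappa$.
\end{proof}

Fragmentation was used to study $C^0$ continuity for area-preserving maps by Le Roux~\cite{LeR} and by Entov, Polterovich, and Py~\cite{EPP}. Here is a version for braids.

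\begin{prop}\label{prop:small}
Let the set $P$ of marked points have pairwise distinct $x$-coordinates. Suppose that every closed vertical strip of width $\rho$ has mass less than $a$, where $a\le\frac14$. If $h$ is a compactly supported homeomorphism that preserves $P$ and moves each point of the plane by at most $\rho$, then its braid satisfies $\|h\|\le8(3+2m)a$.
\end{prop}
\begin{proof}
Let $r=\lceil a/\kappa\rceil$. Since $\kappa<a$, we have $r\kappa\le2a$. For $0<j<n/r$, choose a vertical line $\ell_j$ that misses $P$ and has exactly $jr$ marked points on its left. Consecutive lines are more than $\rho$ apart. So $h(\ell_j)$ lies in the open strip between $\ell_{j-1}$ and $\ell_{j+1}$, where a missing line is understood to be at infinity.

Both $\ell_j$ and $h(\ell_j)$ have $r$ marked points of this strip on their left. By the Schoenflies theorem, there is a homeomorphism $u_j$, compactly supported in the strip, that preserves $P$ and agrees with $h^{-1}$ on $h(\ell_j)$. Let $u$ be the product of the $u_j$ over even $j$. Then $u$ fixes the odd lines pointwise and $uh$ fixes the even lines pointwise. Hence Lemma~\ref{lem:blocks} applies to both with $R=2r$, and $R\kappa\le4a\le1$.
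\end{proof}

Let $|\beta|$ be the least integer $L\ge0$ for which $\beta\Delta^{2L}$ and $\beta^{-1}\Delta^{2L}$ are both positive braids. This quantity is subadditive. A \emph{permutation braid} is a positive braid in which any two strands cross at most once. Permutation braids and their inverses have $|\beta|\le1$.

\begin{lemma}\label{lem:delete}
Let $\beta'$ arise from $\beta$ by deleting a set of strands of total mass $b$ that is invariant under the permutation of $\beta$. Then $|\phi(\beta)-\phi(\beta')|\le|\beta|\,mb$.
\end{lemma}
\begin{proof}
Let $\alpha$ be a positive braid whose strands are divided into two invariant sets, forming braids $\alpha'$ and $\alpha''$. Change crossings so that the second set passes entirely over the first. This does not increase $\phi$, and the result is conjugate to the disjoint union of $\alpha'$ and $\alpha''$. Hence $\phi(\alpha)\ge\phi(\alpha')+\phi(\alpha'')\ge\phi(\alpha')$. For $\alpha=\beta^{\pm1}\Delta^{2L}$ with $L=|\beta|$, this reads
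\[\pm\phi(\beta)+LQ(m)\ge\pm\phi(\beta')+LQ(m-b).\]
The claim follows since $Q(m)-Q(m-b)\le mb$.
\end{proof}

\begin{lemma}\label{lem:weyl}
There is a universal constant $C$ such that, whenever $m\ge1$,
\[\left|\phi(\beta)-\tfrac{\kappa^2}2\writhe(\beta)\right|\le C\,|\beta|\,m^{9/5}.\]
\end{lemma}
\begin{proof}
The function $E=\phi-\frac{\kappa^2}2\writhe$ is a homogeneous quasimorphism of defect at most $m$, and $|E|\le m$ on every Dehn twist. The positive crossing of two adjacent bundles of parallel strands is a product of two factors. One is a power, with exponent less than $r$, of an $r$-th root of the full twist on the $r$ strands involved. The other is the inverse of the full twist on one of the bundles. So $|E|\le3m$ on such a crossing.

Now let $\alpha$ be a permutation braid, and put $J=\lceil m^{1/5}\rceil$. Divide the initial positions, and also the final positions, into $J$ consecutive blocks of mass at most $2m/J$. Factor $\alpha=\alpha_1\alpha_2\alpha_3$ as follows. The braid $\alpha_1$ sorts the strands in each initial block by their final block, keeping ties in order. The braid $\alpha_2$ moves the resulting $J^2$ bundles to their final blocks. The braid $\alpha_3$ sorts each final block. No pair of strands crosses twice, so this is a factorization into permutation braids.

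The braid $\alpha_2$ is a product of at most $J^4$ crossings of bundles, so $|E(\alpha_2)|\le4mJ^4$. Each of $\alpha_1,\alpha_3$ lies between $1$ and the product of the full twists on the blocks. On them, both $\phi$ and $\frac{\kappa^2}2\writhe$ therefore take values in $[0,2m^2/J]$. Altogether $|E(\alpha)|=O(m^{9/5})$.

Finally, if $L=|\beta|$, then $\beta\Delta^{2L}$ is a positive divisor of $\Delta^{4L}$. Hence it is a product of $4L$ permutation braids~\cite{EM}, and the lemma follows.
\end{proof}

\section{The limit of the homogenization of Upsilon}\label{sec:limit}

Let $\mu$ be non-atomic. By \emph{cells} we mean finitely many disjoint open disks whose union has full measure. Only countably many lines have positive measure, so the squares of a generic grid are cells of arbitrarily small diameter. Transporting a grid gives the same inside any closed disk whose interior carries $\mu$. The following is a variant of Lax's approximation theorem~\cite{Lax}.

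\begin{lemma}\label{lem:approx}
Given $f_1,\dots,f_r\in\Hm$, there are braided systems $(f_{l,k},\nu_k)$ converging to $(f_l,\mu)$ for each $l$, with $\nu_k$ independent of $l$.
\end{lemma}
\begin{proof}
Choose small cells $A_i$ and put $m^l_{ij}=\mu(A_i\cap f_l^{-1}A_j)$. For every $l$, the $i$-th row sum and the $i$-th column sum of this matrix both equal $\mu(A_i)$. The equality of these sums, and the vanishing of the entries that are zero, are linear equations with integer coefficients. So there is an arbitrarily close solution of the form $n^l_{ij}/q$, with $q\ge2$ and nonnegative integers $n^l_{ij}$. Let $n_i$ be the common row and column sum.

Choose a set $P$ with $n_i$ points in $A_i$, and give each point mass $1/q$. Choose $X_l$ with $n^l_{ij}$ points in the open set $A_i\cap f_l^{-1}A_j$. Both $X_l$ and $f_l(X_l)$ have $n_i$ points in $A_i$. Hence there are homeomorphisms $h,h'$, supported in the cells, such that $h'f_lh$ preserves $P$. Now let the diameters of the cells and the approximation errors tend to zero.
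\end{proof}

We will compare arbitrary braided systems with the following \emph{model braids}. Let $F$ be a compactly supported $C^1$ diffeomorphism. Fix a compactly supported isotopy $F_\tau$ from the identity to $F$ whose velocity field is uniformly Lipschitz; one exists by Smale's theorem. Take as cells the squares of a grid parallel to the axes. Let $X$ be a finite subset of the cells such that $X$ and $F(X)$ have equally many points in each cell. We require each of these two sets to have pairwise distinct $x$-coordinates and pairwise distinct $y$-coordinates. Choose a bijection $\theta\colon F(X)\to X$ that preserves the cells.

The model braid $\beta(X,\theta)$ is traced in three stages. First follow $F_\tau$. Then move each $z\in F(X)$ vertically to the height of $\theta(z)$. Finally move it horizontally to $\theta(z)$. The last two stages stay in the cells. Hence $\beta(X,\theta)$ is the braid of $hF$ relative to $X$, for some $h$ supported in the cells.

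\begin{lemma}\label{lem:model}
There is a constant $L$, depending only on $F$, with $|\beta(X,\theta)|\le L$.
\end{lemma}
\begin{proof}
We read braid words from the projection to the $x$-axis. In the first stage, the vector between any two points turns with angular speed at most the Lipschitz constant. Superimposing $L_0$ counterclockwise rotations of the plane, for $L_0$ large, makes all these vectors turn counterclockwise, so that all crossings are positive. The same holds for the reversed path. So the first stage contributes at most $L_0$.

The second stage has no crossings. In the third stage the heights are fixed and distinct, and the configurations with these heights form a convex set. We may therefore replace this stage by two linear motions that pass through the configuration on the line $x=y$. One traces a permutation braid and the other the inverse of one. Thus $L=L_0+2$ works.
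\end{proof}

\begin{prop}\label{prop:cauchy}
Let $(f,\mu)$ be non-atomic and supported in an open square $S$, and let $\epsilon>0$. Among systems supported in $S$, there is a neighborhood of $(f,\mu)$ on whose braided members $\phi$ varies by less than $\epsilon$.
\end{prop}
\begin{proof}
Rotate the coordinates so that all horizontal and vertical lines have measure zero, and enlarge $S$ to a square parallel to the axes. Put $M=|\mu|+1$ and fix $0<a\le\frac14$. We make the following choices in order.

Choose $\rho$ such that every closed vertical strip of width $2\rho$ has measure less than $a$. Divide $S$ into square cells $A_i$ so small that each $A_i$ and each $f(A_i)$ has diameter less than $\rho/4$. Let
\[\mathcal E=\{(i,j)\mid f(\overline{A_i})\cap\overline{A_j}\neq\emptyset\}.\]
Choose a smooth compactly supported diffeomorphism $F$, within $\rho/4$ of $f$, such that $A_i\cap F^{-1}A_j\neq\emptyset$ for all $(i,j)\in\mathcal E$. To find it, first perturb $f$ near finitely many points to achieve this open condition, and then approximate by a diffeomorphism. Let $L$ be as in Lemma~\ref{lem:model}, and choose $0<\eta\le1$ with $L\eta\le a$.

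Call a nonnegative matrix \emph{balanced} if its $i$-th row sum equals its $i$-th column sum for every $i$. The matrix $m_{ij}=\mu(A_i\cap f^{-1}A_j)$ is balanced. Choose a balanced rational matrix $m'_{ij}$ with $\sum m'_{ij}>|\mu|-\eta$, which vanishes where $m_{ij}$ does and is strictly smaller than $m_{ij}$ elsewhere. By the semicontinuity of measures of open and closed sets, $(f,\mu)$ has an open neighborhood $\mathcal U$ whose members $(g,\nu)$ satisfy:
\begin{enumerate}[(1)]
\item $g$ is within $\rho/4$ of $f$, and $A_i\cap g^{-1}A_j=\emptyset$ for $(i,j)\notin\mathcal E$;
\item every closed vertical strip of width $\rho$ has $\nu$-measure less than $a$;
\item $|\nu|<|\mu|+\eta$, and $\nu(A_i\cap g^{-1}A_j)\ge m'_{ij}$ for all $i,j$.
\end{enumerate}

Consider two braided systems in $\mathcal U$. We first normalize them within $\mathcal U$. Changing $\phi$ arbitrarily little, we make the masses of their points rational. Next we alter each homeomorphism near its marked points so that it permutes tiny disks around them, and we split each marked point into equally many points in its disk. By Lemma~\ref{lem:basic}(f), this leaves $\phi$ unchanged. In this way we arrange that both systems have points of the same mass $1/q$, and that all $qm'_{ij}$ are integers. After a small conjugation, the marked points lie in the cells and have distinct $x$-coordinates.

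Fix a model braid $\beta_0=\beta(X_0,\theta_0)$, where $X_0$ has $qm'_{ij}$ points in $A_i\cap F^{-1}A_j$. Let $(g,\nu)$ be either of our two systems, with set of marked points $P$. We compare it with $\beta_0$.

The matrix $n_{ij}=\#(P\cap A_i\cap g^{-1}A_j)$ is balanced, vanishes off $\mathcal E$, and satisfies $n_{ij}\ge qm'_{ij}$. So we can enlarge $X_0$ to a set $X$ with $n_{ij}$ points in $A_i\cap F^{-1}A_j$, and extend $\theta_0$ to a bijection $\theta$. Then $\beta_0$ arises from $\beta=\beta(X,\theta)$ by deleting an invariant set of strands of mass less than $2\eta$. Lemmas~\ref{lem:delete} and~\ref{lem:model} give
\[|\phi(\beta)-\phi(\beta_0)|\le2LM\eta\le2Ma.\]

The braid $\beta$ belongs to $hF$ for some $h$ supported in the cells. Choose $h_1$, also supported in the cells, with $h_1(P)=X$. Then $g_0=h_1^{-1}hFh_1$ preserves $P$, and its braid is conjugate to $\beta$. Passing from $g_0$ to $Fh_1$, then to $fh_1$, to $f$, and to $g$ changes the map by at most $\rho/4$ at each step. So $g_0g^{-1}$ moves points by at most $\rho$, and Proposition~\ref{prop:small} gives
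\[|\phi(g,\nu)-\phi(\beta)|\le8(3+2M)a.\]
Thus both systems have $\phi$ within $(24+18M)a$ of $\phi(\beta_0)$. Since $a$ was arbitrary, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Approximating sequences exist by Lemma~\ref{lem:approx}. By Proposition~\ref{prop:cauchy}, the values of $\phi$ along them converge to a common limit. If $(g,\nu)$ is a non-atomic system in the neighborhood $\mathcal U$ above, then its approximants from Lemma~\ref{lem:approx} eventually lie in $\mathcal U$. Hence $|\Phi(g,\nu)-\Phi(f,\mu)|\le\epsilon$, which proves continuity. Conjugation preserves both $\phi$ and convergence, so it preserves $\Phi$.
\end{proof}

\section{Linking numbers and Hofer's metric}\label{sec:props}

\begin{proof}[Proof of Theorem~\ref{thm:props}]
I) Given $f,g\in\Hm$, take approximants $(f_k,\nu_k)$ and $(g_k,\nu_k)$ from Lemma~\ref{lem:approx}. Then $(f_kg_k,\nu_k)$ converges to $(fg,\mu)$, and $(f_k^j,\nu_k)$ converges to $(f^j,\mu)$. So homogeneity and the bound on the defect pass to the limit from Lemma~\ref{lem:basic}.

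If $f$ is supported in a closed disk of mass less than $1$, enlarge the disk slightly. Apply Lemma~\ref{lem:approx} inside the larger disk, and approximate the rest of $\mu$ by fixed points outside. The approximating braids are eventually supported in a disk of mass less than $1$, so they have $\phi=0$.

II) In the proof of Lemma~\ref{lem:approx}, use cells inside the $n$ disks and add the equations stating that the disks have equal mass. The approximating braids then arise from $\beta$ as in Lemma~\ref{lem:basic}(f). They have $\phi=\phi_{\kappa_k}(\beta)$, where $\kappa_k\to\kappa$.

III) In the proof of Lemma~\ref{lem:approx}, use square cells and take $P=X_1$. This shows that $(f,\mu)$ is a limit of braided systems whose braids $\beta_k$ are model braids for $F=f$. Let $\kappa_k$ be the mass of their points.

The writhe of $\beta_k$ is the sum, over ordered pairs of distinct strands, of the number of turns of the vector between them. The first stage contributes $\Ang_f$. This function is bounded and is continuous off the diagonal, which is null for $\mu\times\mu$. The last two stages contribute at most one turn for each pair. Their contribution tends to zero uniformly on pairs at any fixed positive distance, as the cells shrink. Hence $\kappa_k^2\writhe(\beta_k)\to\Lk(f,\mu)$. By Lemmas~\ref{lem:weyl} and~\ref{lem:model},
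\[\left|\Phi(f,\mu)-\tfrac12\Lk(f,\mu)\right|\le CL\,|\mu|^{9/5}\qquad\text{whenever }|\mu|>1,\]
where $L$ depends only on $f$. Apply this to $s\mu$.

IV) We drop $\mu$ from the notation. Let $\mathcal G$ be the group of area-preserving homeomorphisms with compact support in $D$. Divide $D$ into $N$ concentric rings and $N$ sectors, so that all $N^2$ cells have equal area. Let $P_N$ consist of one point in each cell, placed symmetrically, with mass $s/N^2$. For $f\in\mathcal G$, the matrix $\mu(A_i\cap f^{-1}A_j)$ is a multiple of a doubly stochastic matrix. So some permutation matrix is supported on its nonzero entries. As in Lemma~\ref{lem:approx}, there are $f_N\to f$ preserving $P_N$.

Let $H=H(a)$ be radial, with rotation profile $\vartheta=-H'$. Approximate $\psi_H$ by radial twists $R_N$ that turn the $i$-th circle of $P_N$ by a multiple $\vartheta_i$ of $1/N$. The braid of $R_N$ is $\prod_i\zeta_i^{N\vartheta_i}$, where $\zeta_i$ advances the $i$-th circle by one step. The $\zeta_i$ commute, and $\zeta_i^N=T_iT_{i-1}^{-1}$, where $T_i$ is the Dehn twist around the first $i$ circles. Hence
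\[\phi(R_N)=\sum_i\vartheta_i\left(Q\bigl(\tfrac{is}N\bigr)-Q\bigl(\tfrac{(i-1)s}N\bigr)\right)\longrightarrow\int_0^s\vartheta\,dQ=H(1)+\dots+H(k).\]
This is the second claim.

Next, let $\mathcal C=\{g\in\mathcal G\mid\Phi(fg)\ge\Phi(f)\text{ for all }f\in\mathcal G\}$. This is a closed semigroup, invariant under conjugation. The braid $\zeta_i$ is the product of $N-1$ positive half twists along arcs of its circle and the counterclockwise push of one point around the inner circles. So $\zeta_i\ge1$. If $\vartheta\ge0$, we may take all $\vartheta_i\ge0$, and then $\phi(f_NR_N)\ge\phi(f_N)$. Thus $\mathcal C$ contains the flow of every radially decreasing bump function. By conjugation, it also contains the flows of translates of small such bumps.

By mollifying and taking Riemann sums, every smooth $H\ge0$ with compact support is a $C^2$ limit of finite positive combinations of these translates. The Trotter product formula now shows that $\psi_H\in\mathcal C$. Approximating by Hamiltonians that are piecewise constant in time gives the same for time-dependent $H_\tau\ge0$.

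Finally, let $H_\tau$ and $f$ be arbitrary. Choose a radial cutoff $\chi\ge0$ with compact support in $D$. We take it equal to $1$ on a concentric disk that contains the supports of $f$ and $H$ and the circles $a=1,\dots,k$. Choose a smooth function $c(\tau)\ge\max H_{1-\tau}$, and let $R$ be the time-one map of $c(\tau)\chi$. It commutes with $f$ and $\psi_H$, and $\Phi(R)=k\int c$. The Hamiltonian $c(\tau)\chi-H_{1-\tau}$ is nonnegative and generates $\psi_H^{-1}R$. Therefore
\[\Phi(f\psi_H)\le\Phi(fR)=\Phi(f)+k\int_0^1c(\tau)\,d\tau.\]
This gives the upper bound. The lower bound follows by applying it to $f\psi_H$ and $\psi_H^{-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ext}]
We argue as in~\cite{CHMSS2}. Let $V$ be the space of real sequences modulo those that tend to zero. By Theorem~\ref{thm:props}.I, the map
\[\Hm\to V,\qquad f\mapsto\bigl(2\Phi(f,k\mu)/k^2\bigr)_{k\ge1}\]
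is a homomorphism. By Theorem~\ref{thm:props}.III, it sends a $C^1$ diffeomorphism to the constant sequence $\Lk(f,\mu)$. Compose it with any linear functional on $V$ that sends the constant sequence $1$ to $1$. The resulting homomorphism is nonzero, because a smooth Dehn twist along a circle surrounding the support of $\mu$ has $\Lk=|\mu|^2$.
\end{proof}

\section{Examples and singularities of Upsilon}\label{sec:examples}

For $\kappa$ slightly less than $\frac25$, a $5$-braid behaves like a braid on the sphere with a light sixth strand at infinity. In $\beta_M$, this light strand circles each of two overlapping disks $M$ times. Its effect grows linearly in $M$ until it reaches a bound set by the heavy strands, and the crossover is a singularity.

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
Since $\writhe(\beta_M)=8M$, the formula is equivalent to
\begin{equation}\label{eq:goal}
\phi_\kappa(\beta_M)=2M(3\kappa-1)+\min\{M(2-5\kappa),\,1-2\kappa\}
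\end{equation}
for $\frac13\le\kappa\le\frac25$. By continuity, we may assume that $\kappa=p/q$ lies strictly between these bounds. From now on, $\phi=\phi_{1/q}$.

\emph{Step 1: moving the point at infinity.}
Place the five marked points on a horizontal line. The braid $\xi$ is the twist around points $3,4,5$ times the inverse twist around points $1,2$. Its conjugate is the twist around points $1,4,5$ times the inverse twist around points $2,3$. After a rotation of the picture, the curve around $1,4,5$ passes below $2$ and $3$.

Replace each marked point by a cluster of $p$ points of mass $1/q$. Add $e=2q-5p$ idle points far above the second cluster. By Lemma~\ref{lem:basic}(a) and (f), the corresponding product of twists has $\phi$ equal to $\phi_\kappa(\beta_M)$. There are now $N=2q$ points, and the total mass is $2$.

Let $A$ and $B$ be disks around the first and third clusters. Let $Z$ be a disk around a vertical column, with the $e$ new points on top and the second cluster below. Thus $A,Z,B$ stand in a row, with $A$ and $B$ level with the bottom of $Z$. Let $U_0$, $V_0$, and $W_0$ be the standard disks around $A\cup Z$, $Z\cup B$, and $A\cup Z\cup B$. Let $U_j,V_j,W_j,Z_j$ arise from $U_0,V_0,W_0,Z$ by cutting off the top $j$ points of the column. Put
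\[u_j=T_{U_0}T_{U_j}^{-1},\qquad v_j=T_{V_0}T_{V_j}^{-1},\qquad w_j=T_{W_0}T_{W_j}^{-1}.\]
On the sphere, the curves around the clusters $3,4,5$ and $1,4,5$ are isotopic to $\partial U_0$ and $\partial V_0$. So our braid has the same image in the mapping class group of the sphere as $\alpha=u_e^Mv_e^M$. In passing to $\alpha$, we replaced $2M$ twists around $3p$ points by twists around $N-3p$ points. Each replacement lowers the writhe by $(6p-N)(N-1)$. Lemma~\ref{lem:sphere} gives
\[\phi_\kappa(\beta_M)=2M(3\kappa-1)+\phi(\alpha).\]
It remains to show that $\phi(\alpha)=\min\{M(2-5\kappa),1-2\kappa\}$. We record the masses: $U_0$ and $V_0$ have mass $2-3\kappa<1$, while $W_0$ has mass $2-2\kappa$ and $W_e$ has mass $3\kappa$, both in $(1,2)$.

\emph{Step 2: two comparisons.}
Choose an arc that runs down the column and then through $B$ and $A$. In the generators along this arc, $T_{V_i}T_{V_{i+1}}^{-1}$ is the word
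\[\sigma_{i+1}\cdots\sigma_{r-1}\,\sigma_{r-1}\cdots\sigma_{i+1},\]
where $r$ is the number of points in $V_0$. The same holds for $W$ with a larger $r$. Deleting positive letters lowers a braid in the order $\le$. So these words decrease as $i$ grows and increase with $r$. Since $v_j$ is the product of the first $j$ of them, we obtain
\begin{equation}\label{eq:compare}
v_e\le w_e,\qquad\text{and}\qquad v_j\le v_e^M\ \text{ for }j\le Me,
\end{equation}
as long as $j$ is less than the number of points in $Z$. By symmetry, $u_j\le u_e^M$ for the same $j$.

\emph{Step 3: upper bounds.}
We have $\phi(u_e)=0$, and $T_{W_0}$ commutes with all the braids involved. By~\eqref{eq:compare} and Lemma~\ref{lem:basic}(e),
\[\phi(\alpha)\le\phi(u_e^Mw_e^M)\le M\bigl(Q(2-2\kappa)-Q(3\kappa)\bigr)=M(2-5\kappa).\]

Also $\alpha\le T_{U_0}^MT_{V_0}^M$. In $B_3$, with $\Delta=\sigma_1\sigma_2\sigma_1$, we have
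\[\Delta^{-2}\sigma_1^{2M}\sigma_2^{2M}=\sigma_1^{2M}\Delta^{-1}\sigma_1^{2M}\Delta^{-1},\]
and the right side is a word in $\sigma_1^{\pm1}$ and $\sigma_2^{-1}$. Cable this identity with the bundles $A,Z,B$. The left side becomes $T_{W_0}^{-1}T_{U_0}^MT_{V_0}^M$, up to powers of $T_A,T_Z,T_B$. These commute with it and have $\phi=0$. On the right side, deleting the negative crossings that come from $\sigma_2^{-1}$ can only increase $\phi$. Any two bundles have total mass at most $1$, so what remains lies on the first $q$ strands and has $\phi=0$. Hence
\[\phi(\alpha)\le\phi(T_{W_0})=1-2\kappa.\]

\emph{Step 4: the lower bound.}
Let $j=\min\{Me,\,q-2p\}$. This is less than the number $2(q-2p)$ of points in $Z$. By~\eqref{eq:compare}, $\phi(\alpha)\ge\phi(u_jv_j)$. Let $Y$ be the disk around $A\cup B$ that passes below the column. For $i=0$ and $i=j$, the lantern relation~\cite{FM} reads
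\[T_{U_i}T_{V_i}=T_{W_i}T_{Z_i}T_AT_BT_Y^{-1}.\]
Depending on conventions, $U$ and $V$ may have to be interchanged in both relations. This is harmless, as $\phi(u_jv_j)=\phi(v_ju_j)$. Dividing one relation by the other gives
\[T_{U_0}\,v_j\,T_{U_j}^{-1}=T_{W_0}\bigl(T_{Z_0}T_{Z_j}^{-1}\bigr)T_{W_j}^{-1}\ge w_j.\]
The left side is conjugate to $u_jv_j$. Therefore
\[\phi(\alpha)\ge Q(2-2\kappa)-Q(2-2\kappa-\tfrac jq)=\tfrac jq=\min\{M(2-5\kappa),\,1-2\kappa\}.\]
This proves~\eqref{eq:goal}.

\emph{Step 5: knots.}
For $M\ge2$, the function $\HU_{\beta_M}$ has a singularity at $t_M=\frac{4M-2}{5M-2}$, which lies in $(\frac23,\frac45)$. For example, $t_2=\frac34$. A pointwise limit of functions that are affine on an interval is affine there. So every neighborhood of $t_M$ contains a singularity of $\Upsilon_K$, where $K$ is the closure of $\beta_M^k\varepsilon_k$ for some $k$. The $t_M$ are distinct, so there are infinitely many such singularities. Finally, no fraction with denominator at most $5$ lies strictly between $\frac13$ and $\frac25$.
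\end{proof}

\section{Questions}\label{sec:questions}

On radial Hamiltonians, Theorem~\ref{thm:props}.IV gives the same kind of formula as the homogenized spectral invariants of a link of $k$ concentric circles~\cite{CHMSS,PS}.

\begin{question}\label{q:spectral}
For area, does $\Phi$ agree with those invariants, taken with $\mathbb{Z}/2$ coefficients and suitably normalized? In particular, does the case $s=2$ recover the Entov--Polterovich quasimorphism?
\end{question}

Theorem~\ref{thm:sing} rules out a finite set of possible singularities, which was the route to piecewise linearity proposed in~\cite{FH}. It does not decide their Question~7.1, which asks whether $\HU_\beta$ is piecewise linear for each fixed braid $\beta$.

\begin{question}
For fixed $n$, is the closure of the set of all singularities of $\Upsilon_K$, where $K$ ranges over closures of $n$-braids, countable?
\end{question}

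\end{document}
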